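\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\tra}{\operatorname{tr}}
\newcommand{\conn}{\operatorname{conn}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BG}{B\overline{\Gamma}{}^{\,r}_q}
\newcommand{\BD}{B\overline{\mathrm{Diff}}{}^{\,r}_c(\R^q)}
\newcommand{\Ao}{\mathring{A}}
\renewcommand{\epsilon}{\varepsilon}

\title{The connectivity of Haefliger's classifying space for non-smooth foliations: the case below $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classifying space for framed foliations of codimension $q$ and class $C^r$ is shown to be $(q+j)$-connected whenever $j(r-1)<q$. This proves the Haefliger--Thurston conjecture for $1<r<2$, and for $r=2$ in every degree but the last. In the other direction, Toeplitz compressions of flat connections give a Bott vanishing theorem in class $C^{1+\alpha}$ for every $\alpha>0$. For $q\geq 2$ the connectivity is therefore $q/\alpha$, up to an error bounded in terms of $q$. It is exactly $2q$ when $q/(q+1)<\alpha<1$.
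\end{abstract}

\section*{Introduction}

This paper concerns the way in which the obstructions to integrating a plane field depend on the regularity required of the foliation. By work of Haefliger \cite{haefliger} and Thurston \cite{thurstonex}, the obstructions in codimension $q$ and class $C^r$ take their values in the homotopy groups of the fibre of
\[\BG\longrightarrow B\Gamma^r_q\longrightarrow B\mathrm{GL}_q(\R).\]
For $r\geq2$, Bott \cite{bott} proved that the real Pontryagin classes of the normal bundle vanish in degrees above $2q$, and the Godbillon--Vey class shows that $\BG$ is not $(2q+1)$-connected. The \emph{Haefliger--Thurston conjecture} predicts that $\BG$ is $2q$-connected, see \cite{thurston} and the discussions in \cite{hurder} and \cite{nariman}. Its equivalent form for diffeomorphism groups is
\begin{equation}
\label{conjecture}
H_j(\BD;\Z)=0\quad\mbox{for}\quad 1\leq j\leq q.
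\end{equation}

The case $j=1$ is due to Thurston \cite{thurston} for $r=\infty$ and to Mather \cite{mather} for integers $r\neq q+1$. Tsuboi proved vanishing in degree $j$ for $1\leq r<[(q+1)/j]-1$, see \cite{tsuboihom} and also \cite{tsuboiconn}. In \cite{tsuboi} he proved that $\BG$ is contractible for $r=1$, so Bott's obstruction disappears somewhere between $C^2$ and $C^1$. Hurder and Katok \cite{hk} extended the Godbillon--Vey class below $C^2$, in codimension one to class $C^{1+\alpha}$ with $\alpha>1/2$. Two questions remain in this range: whether \eqref{conjecture} holds, and whether any obstruction survives for small $\alpha>0$. To our knowledge the second has been open, and so has the first for $q\geq2$, apart from what the methods of \cite{tsuboi} may give very close to $r=1$. We answer the first affirmatively for all $q$, and the second for $q\geq 2$.

The starting point is Goffeng's formula for the degree of a H\"older continuous mapping \cite{goffeng}, which builds on Connes' index formula \cite{connes}. There a H\"older symbol is compressed to a Toeplitz operator, and the invariant is written as the trace of a product of $p$ commutators. Each commutator gains a factor $\epsilon^\alpha$ at scale $\epsilon$, so any positive exponent can be compensated by taking $p\alpha$ larger than the dimension. The derivative of the holonomy of a $C^{1+\alpha}$ foliation is a H\"older symbol on a transversal of dimension $q$. We compress the flat connection that it defines by a projection $\Pi$, localized at the transverse scale $\epsilon$. The resulting Pontryagin forms are products of commutators,
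\[\tra\Omega^k=\tra\big(\Pi\,[\rd+A,\Pi]^{2k}\big),\]
and they are of size $\epsilon^{p\alpha-q}$, where $p$ counts the factors which gain $\epsilon^\alpha$. Letting $\epsilon\to0$ gives a vanishing theorem.

The same count, read in the opposite direction, gives the connectivity. A $j$-cycle of foliated products can be cut into about $n^j$ pieces of size $1/n$. These fit into disjoint balls of radius $\epsilon\approx n^{-j/q}$, at the cost of a factor $\epsilon^{-\alpha}$ in the $C^{1+\alpha}$-norm. If $j\alpha<q$ the norm has decreased, and a fixed point of this operation shows that the cycle bounds. Cutting cycles and moving the pieces into disjoint balls is an idea of Tsuboi, and proving triviality by a fixed point is an idea of Mather. The difficulty is that the pieces are not cycles. Our contribution is to close them up into cycles of one fixed shape, with a Lipschitz constant independent of $n$. This is achieved by proving the theorem for Lipschitz families and applying the method of acyclic models.

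The method does not prove \eqref{conjecture} for $r>2$, and for $r=2$ it misses the degree $j=q$. We return to these limitations at the end of the paper.\\

In the first section we recall the classifying spaces and the Mather--Thurston theorem, and we replace foliated products by flat connections. The second section contains the commutator estimate. With $N:=q(q+1)/2$, it shows that the real Pontryagin classes of degree $2k$ vanish in class $C^{1+\alpha}$ as soon as
\[\alpha\max(k,\,2k-q-N)>q,\]
see Theorem \ref{bottthm}.

The third section is devoted to the fixed point argument. In the fourth section the results are combined. We obtain that
\[H_j(\BD;\Z)=0\quad\mbox{whenever}\quad j\geq 1\quad\mbox{and}\quad j(r-1)<q,\]
see Theorem \ref{mainthm}, and that for $q\geq2$ and $r=1+\alpha\leq 2$ the connectivity satisfies
\[q+\frac q\alpha-1\leq \conn\BG\leq q+\frac q\alpha+N+2.\]
It follows, for instance, that a plane field of dimension at most its codimension $q\geq2$ is always homotopic to a $C^2$ foliation. In odd codimension $q\geq3$ we find that $2-1/(q+1)$ is the exact threshold of regularity for Bott's theorem.

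\section{Foliated products as flat connections}

Throughout, $q\geq1$ is an integer and $r\geq1$ is a real number. If $r$ is not an integer, class $C^r$ means that the derivatives of order $\lfloor r\rfloor$ are locally H\"older continuous of exponent $r-\lfloor r\rfloor$. Homology has integer coefficients unless otherwise indicated. We write $a\lesssim b$ for an inequality up to a constant factor.

Let $\Gamma^r_q$ be the groupoid of germs of local $C^r$-diffeomorphisms of $\R^q$. A $\Gamma^r_q$-structure on a space consists of an open cover $(U_i)$, continuous mappings $f_i:U_i\to\R^q$, and a continuous cocycle of germs $\gamma_{ij}$ carrying $f_j(x)$ to $f_i(x)$. The derivatives of these germs define the normal bundle $\nu$. The space $B\Gamma^r_q$ classifies such structures up to concordance \cite{haefliger}, and $\BG$ is the homotopy fibre of the mapping that classifies $\nu$. We let $\conn \BG$ be the supremum of the $d$ for which $\BG$ is $d$-connected. By obstruction theory, every vector bundle of rank $q$ on a complex of dimension at most $\conn\BG+1$ is the normal bundle of a $\Gamma^r_q$-structure.

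Let $\Diff^r_c(\R^q)$ be the group of compactly supported $C^r$-diffeomorphisms. A \emph{foliated product} over the simplex $\Delta^i$ is a mapping $\sigma:\Delta^i\to \Diff^r_c(\R^q)$, continuous in the $C^r$-norm and with supports in a common compact set. We identify $\sigma$ with $t\mapsto\sigma(t)\circ g$ for any fixed $g$ in the group. Foliated products form a simplicial set, whose realization is $\BD$.

\begin{thm}[Haefliger \cite{haefliger}, Mather \cite{matherhom}, Thurston \cite{thurston}]
\label{mt}
The space $\BG$ is $q$-connected, and there is a mapping $\BD\to\Omega^q\BG$ inducing an isomorphism in homology.
\end{thm}

See also \cite{mcduff}. We use this theorem for real $r$, as is done in Tsuboi's work \cite{tsuboihom}, \cite{tsuboiconn}. It is needed only to pass from $\BD$ to $\BG$, and plays no role in Theorems \ref{bottthm}, \ref{lipthm} and \ref{mainthm}.

For a vector field $X$ on $\R^q$, let $[X]_r$ be the supremum of $|D^rX|$ if $r$ is an integer. Otherwise let it be the H\"older seminorm of $D^{\lfloor r\rfloor}X$ of exponent $r-\lfloor r\rfloor$. On fields supported in a fixed compact set this is equivalent to the $C^r$-norm. A \emph{similarity} will mean a mapping $S(y)=\rho y+b$ with $\rho>0$. If the fields $X_1,\ldots,X_M$ have pairwise disjoint supports, then
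\begin{equation}
\label{scaling}
[S_*X]_r=\rho^{1-r}[X]_r\quad\mbox{and}\quad \Big[\sum_b X_b\Big]_r\leq 2\max_b\,[X_b]_r.
\end{equation}
The second estimate holds since two given points meet at most two of the supports.

We realize $\Delta^i$ as $\{0\leq t_1\leq\cdots\leq t_i\leq1\}$. A \emph{connection} on $\Delta^i$ with support in the compact set $Q\subseteq\R^q$ is a form $\omega=\sum_a\omega_a(t,y)\rd t_a$, where each $\omega_a(t,\cdot)$ is a vector field supported in $Q$. We require that the $y$-derivatives of order at most $\lfloor r\rfloor$ are continuous in $(t,y)$, and that
\[\|\omega\|:=\max_a\sup_t\,[\omega_a(t,\cdot)]_r<\infty.\]
These connections form a Banach space. Transport along a polygonal path $t(s)$ is the flow of the equation $\dot y=\sum_a\omega_a(t(s),y)\dot t_a(s)$. The connection is \emph{flat} if transport around each polygonal loop is the identity.

Let $Z_i(Q)$ be the set of flat connections. Transport depends continuously on $\omega$, so $Z_i(Q)$ is a complete metric space. The following operations are bounded, linear and preserve flatness: pull-back by an affine mapping of simplices, push-forward by a smooth diffeomorphism, and addition of connections supported in disjoint balls. In particular $Z_\bullet:=\bigcup_QZ_\bullet(Q)$ is a simplicial set. It has a single vertex.

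\begin{lem}
\label{straight}
Transport defines a surjection $H_*(Z_\bullet)\to H_*(\BD)$.
\end{lem}

\begin{proof}
For flat $\omega$, let $\sigma(t)$ be the transport from $0$ to $t$. It is a $C^r$-diffeomorphism, bounded in $C^r$ uniformly in $t$, by the usual estimates for flows. The equation $\partial_{t_a}\sigma=\omega_a(t,\sigma)$ then shows that $\sigma$ is Lipschitz in $t$ for the $C^r$-norm. We obtain a simplicial mapping.

Take a cycle of foliated products. After barycentric subdivision we may assume that each of its simplices satisfies $|D(\sigma(t)\circ\sigma(t')^{-1})-I|\leq1/2$ for all $t$ and $t'$. Let $g_0,\ldots,g_i$ be the values of $\sigma$ at the vertices, and put $\hat\sigma(t):=\sum_a\tau_a(t)g_a$, where $\tau_a$ are the barycentric coordinates. Composed with $g_0^{-1}$, the mapping $(1-s)\sigma(t)+s\hat\sigma(t)$ has derivative within $1/2$ of $I$ and is the identity outside a compact set. It therefore belongs to $\Diff^r_c(\R^q)$ for $0\leq s\leq1$.

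This homotopy commutes with faces and with composition on the right, so we may replace every $\sigma$ by $\hat\sigma$. Finally, $\hat\sigma$ is the transport of the flat connection
\[\sum_{a=1}^i\big((g_a-g_0)\circ\hat\sigma(t)^{-1}\big)\,\rd\tau_a,\]
which has the required regularity.
\end{proof}

\section{The Pontryagin forms of a Toeplitz connection}

In this section $r=1+\alpha$ with $0<\alpha\leq1$, and $N=q(q+1)/2$. Bott's connection involves second derivatives of the holonomy and is not available. We replace it by a compression of a flat connection of infinite rank, in order to prove the following.

\begin{thm}
\label{bottthm}
If $\alpha\max(k,2k-q-N)>q$, then every class in $H^{2k}(B\mathrm{GL}_q(\R);\R)$ pulls back to zero on $B\Gamma^r_q$.
\end{thm}

Let $M$ be a compact smooth manifold, possibly with boundary, carrying a $\Gamma^r_q$-structure. Haefliger's graph construction \cite{haefliger} glues neighborhoods of the graphs of the $f_i$ in $U_i\times\R^q$ to a $C^r$-manifold $E$, with a submersion $E\to M$ and a continuous section $s$. The gluing mappings are locally of the form $(x,y)\mapsto(x,\gamma(y))$, and $\nu$ is the restriction to $s$ of the vertical tangent bundle. Smoothing $s$ one chart at a time, we may assume that it is $C^1$. This does not change the isomorphism class of $\nu$. Let $y_i$ be the fibre coordinate over $U_i$, and let $(\chi_i)$ be a finite smooth partition of unity subordinate to the cover.

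We cover $s(M)$ by finitely many \emph{boxes} $U\times D$, where $D$ is a closed ball in one of the fibre coordinates $y$. In a box the section is the graph of a $C^1$-mapping $f$ from $U$ to a compact subset of the interior of $D$. The boxes are taken so small that $y_i=\gamma_i(y)$ for a $C^r$-embedding $\gamma_i$ of $D$, whenever $\chi_i$ does not vanish identically on $U$. All estimates below are made in a box. The symbol $\rd$ denotes the differential in $x$ at fixed $y$, which does not depend on the fibre coordinate.

Choose a smooth vector bundle $V$ and a continuous isomorphism $V\cong\nu$. Express the isomorphism in the coordinate $y_i$, and approximate it by a smooth bundle mapping $\Psi_i:V|_{U_i}\to\R^q$. Then
\[\Phi(x,y):=\sum_i\chi_i(x)D\gamma_i(y)^{-1}\Psi_i(x)\]
is a globally defined mapping from $V$ to the vertical tangent bundle near $s(M)$. If the approximations are close and the boxes are small, it is invertible. In a smooth local frame of $V$ put $A:=\Phi^{-1}\rd\Phi$. This form is smooth in $x$ and $\alpha$-H\"older in $y$, and
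\begin{equation}
\label{flatness}
\rd A+A\wedge A=0.
\end{equation}
It transforms as a connection form under a change of frame. A change of fibre coordinate multiplies $\Phi$ from the left by a matrix independent of $x$, and so leaves $A$ unchanged.

To localize at the transverse scale $\epsilon$, define
\[R(x,y):=\sum_i\chi_i(x)|\gamma_i(y)-\gamma_i(f(x))|^2,\qquad w(x,y):=\sum_i\chi_i(x)|\det D\gamma_i(y)|.\]
The function $R$ and the density $w\,\rd y$ are independent of the box, and $R$ is comparable to $|y-f(x)|^2$. Fix a smooth $\psi:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For small $\epsilon>0$ put
\[\phi(x,y):=c(x)\,\psi(R/\epsilon^2)\,w^{1/2},\]
where $c(x)>0$ is determined by $\int\phi^2\rd y=1$. Then $c$ is comparable to $\epsilon^{-q/2}$, the function $\phi$ is $C^1$ in $x$, and it is supported where $|y-f(x)|\lesssim\epsilon$.

By \eqref{flatness}, $\rd+A$ is a flat connection on the bundle with fibre $L^2(D)\otimes V_x$. Let $\Pi$ be the projection onto $\phi\otimes V_x$. The Toeplitz compression $\Pi(\rd+A)\Pi$ is the connection $\rd+\bar A$ on $V$ given by
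\[\bar A:=\int A\,\phi^2\,\rd y.\]
It is globally defined and of class $C^1$. Let $\Omega$ be its curvature and put $\Ao:=A-\bar A$. The H\"older continuity of $A$ gives
\begin{equation}
\label{hankel}
\int\Ao\,\phi^2\rd y=0\quad\mbox{and}\quad\|\phi\Ao\|_{L^2(D)}\lesssim\epsilon^\alpha.
\end{equation}

\begin{lem}
\label{curvature}
The curvature is given by
\[\Omega=\int(\rd\phi-\phi\Ao)\wedge(\rd\phi+\phi\Ao)\,\rd y=\int\big(2\phi\,\rd\phi\wedge\Ao-\phi^2\Ao\wedge\Ao\big)\rd y.\]
\end{lem}

\begin{proof}
Since $\int\phi\,\rd\phi\,\rd y=0$, equation \eqref{flatness} gives
\[\rd\bar A=\int\big(2\phi\,\rd\phi\wedge\Ao-\phi^2A\wedge A\big)\rd y.\]
By \eqref{hankel}, $\int\phi^2A\wedge A\,\rd y=\bar A\wedge\bar A+\int\phi^2\Ao\wedge\Ao\,\rd y$. This proves the second expression. The first agrees with it since $\rd\phi$ is a scalar one-form.
\end{proof}

The two factors in the first expression are the kernels of the off-diagonal parts of $[\rd+A,\Pi]$, that is, of the Hankel operators. They are small except in finitely many directions, which come from the position and the shape of the support of $\phi$. Treating the shape as additional transverse variables is suggested by Connes' use of the bundle of metrics, see Chapter III of \cite{connes}.

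\begin{lem}
\label{directions}
In a box there are $N$ bounded scalar one-forms $\theta_{ab}$, $a\leq b$, independent of $\epsilon$, such that
\[\Omega=\sum_{a=1}^q\rd f_a\wedge\beta_a+\sum_{a\leq b}\theta_{ab}\wedge\beta_{ab}+\beta,\]
where $|\beta_a|\lesssim\epsilon^{\alpha-1}$, $|\beta_{ab}|\lesssim\epsilon^\alpha$ and $|\beta|\lesssim\epsilon^{2\alpha}$.
\end{lem}

\begin{proof}
We have
\[\rd\phi=\phi\,\rd\log c+\tfrac12\phi\,\rd\log w+\epsilon^{-2}e\,\rd R,\quad\mbox{where}\quad e:=c\,w^{1/2}\psi'(R/\epsilon^2).\]
The function $e$ is bounded in $L^2(D)$ uniformly in $\epsilon$. Put $v:=y-f(x)$, so that $|v|\lesssim\epsilon$ on the supports of $\phi$ and $e$. On these supports $\rd\log w$ differs by $O(\epsilon^\alpha)$ from its value at $y=f(x)$. Furthermore,
\[\rd R=\sum_i|\gamma_i(y)-\gamma_i(f)|^2\,\rd\chi_i-2\sum_i\chi_i\big\langle\gamma_i(y)-\gamma_i(f),D\gamma_i(f)\,\rd f\big\rangle.\]
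The second sum is a combination of the forms $\rd f_a$ with coefficients $O(\epsilon)$. Define $\theta_{ab}$ by
\[\sum_i|D\gamma_i(f)v|^2\,\rd\chi_i=\sum_{a\leq b}v_av_b\,\theta_{ab}.\]
Since $\gamma_i$ is $C^{1+\alpha}$, the first sum in $\rd R$ differs from this expression by $O(\epsilon^{2+\alpha})$. Altogether
\[\rd\phi=\phi\,\lambda+\sum_au_a\,\rd f_a+\sum_{a\leq b}u_{ab}\,\theta_{ab}+\zeta,\]
where the one-form $\lambda$ is independent of $y$, and the norms of $u_a$, $u_{ab}$ and $\zeta$ in $L^2(D)$ are $O(\epsilon^{-1})$, $O(1)$ and $O(\epsilon^\alpha)$ respectively.

Insert this in Lemma \ref{curvature}. The term with $\lambda$ vanishes by \eqref{hankel}. The remaining terms are estimated by \eqref{hankel} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}
\label{count}
If $F$ is a homogeneous polynomial of degree $k$ on $q\times q$-matrices, then
\[|F(\Omega)|\lesssim\epsilon^{\alpha\max(k,\,2k-q-N)-q}.\]
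\end{lem}

\begin{proof}
Expand a wedge product of $k$ entries of $\Omega$ using Lemma \ref{directions}. In a non-zero term each scalar one-form $\rd f_a$ or $\theta_{ab}$ occurs at most once. Such a term therefore has $l\leq q$ factors of the first kind, $l'\leq N$ of the second, and $k-l-l'\geq0$ of the third. It is bounded by a constant times $\epsilon$ to the power
\[l(\alpha-1)+l'\alpha+2\alpha(k-l-l')=\alpha k-l+\alpha(k-l-l').\]
This exponent is at least $\alpha k-q+\alpha\max(0,k-q-N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bottthm}]
By Thom's theorem, the real homology of any space is spanned by images of closed oriented smooth manifolds. It is therefore enough to show that the characteristic number of $\nu$ vanishes when $M$ is such a manifold, of dimension $2k$.

This number equals $\int_MF(\Omega)$ for an invariant polynomial $F$ of degree $k$, and for every small $\epsilon$. Indeed, the Chern--Weil formula extends to $C^1$-connections by approximation. By Lemma \ref{count} the integral tends to zero with $\epsilon$.
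\end{proof}

The same estimate shows that the Godbillon--Vey number persists slightly below $C^2$. This phenomenon is due to Hurder and Katok \cite{hk}, and we include a proof of the consequence that we need.

\begin{prop}
\label{gv}
If $\alpha>q/(q+1)$, then $\BG$ is not $(2q+1)$-connected.
\end{prop}

\begin{proof}
The Godbillon--Vey class of a smooth structure with trivial normal bundle is represented, up to a constant, by $h\wedge(\rd h)^q$. Here $h$ is the trace of the form of a Bott connection in a global frame, and a Bott connection is one whose form in each foliation chart is a combination of the $\rd f_a$. This class is non-zero for the foliation of a compact quotient of $\mathrm{SL}_{q+1}(\R)$ defined by the stabilizer of a line, see \cite{bh} and \cite{kt}. By Thom's theorem there is a closed oriented manifold $M_0$ of dimension $2q+1$, carrying a smooth structure with trivial normal bundle and non-zero Godbillon--Vey number.

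Suppose that $\BG$ is $(2q+1)$-connected. Then $M:=M_0\times[0,1]$ carries a $\Gamma^r_q$-structure which is the given one near $M_0\times\{0\}$ and is constant near $M_0\times\{1\}$. Its normal bundle is trivial. We carry out the construction above with $V=M\times\R^q$, using only smooth charts near $\partial M$ and leaving $s$ unchanged there. For $h_\epsilon:=\tra\bar A$ we have $\rd h_\epsilon=\tra\Omega$, so Stokes' theorem and Lemma \ref{count} give
\[\int_{\partial M}h_\epsilon\wedge(\rd h_\epsilon)^q=\int_M(\tra\Omega)^{q+1}=O(\epsilon^{(q+1)\alpha-q})\to0.\]

On $\partial M$ all data are smooth, and the substitution $y=f(x)+\epsilon v$ shows that $\bar A$ converges in $C^1$ to $A(x,f(x))$. With $\Phi_0(x):=\Phi(x,f(x))$, this limit equals
\[\Phi_0^{-1}\rd\Phi_0-\sum_a\Phi_0^{-1}(\partial_{y_a}\Phi)(x,f(x))\,\rd f_a,\]
which is a Bott connection. Thus the two ends of $M$ have the same Godbillon--Vey number, a contradiction.
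\end{proof}

\section{The homology of Lipschitz families of flat connections}

We return to an arbitrary real $r\geq1$. Let $P$ be a non-empty metric space and $U\subseteq\R^q$. We define a simplicial set $K_U(P)$, whose $i$-simplices are the Lipschitz mappings $P\to Z_i(Q)$ with $Q\subseteq U$ compact. Such a mapping need not be bounded. We write $K(P)$ when $U=\R^q$. If $P$ is a point, then $K(P)=Z_\bullet$. A Lipschitz mapping $g:P'\to P$ induces a simplicial mapping $g^\#:K(P)\to K(P')$ by composition.

\begin{thm}
\label{lipthm}
If $j\geq1$ and $j(r-1)<q$, then $H_j(K(P))=0$ for every $P$.
\end{thm}

The proof is an induction on $j$, and the families are needed for the inductive step. We begin with two operations that do not change homology classes. Chains are not normalized.

\begin{lem}
\label{similarity}
Push-forward by a similarity $S$ induces the identity on $H_*(K(P))$.
\end{lem}

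\begin{proof}
A given cycle is supported in some closed ball $Q$. Choose a smooth compactly supported isotopy $\varphi_s$ with $\varphi_0=\mathrm{id}$ and $\varphi_1=S$ near $Q$, and let $\xi_s$ be its generating vector field. For $\omega\in Z_i(Q)$ with transport $\sigma$, the form
\[\varphi_{s*}\omega+\xi_s\,\rd s\]
is a connection on $\Delta^i\times[0,1]$. It is flat, since its horizontal sections are $(t,s)\mapsto\varphi_s(\sigma(t)y)$. It depends on $\omega$ in an affine and Lipschitz way, and is compatible with faces. Restricting it to the simplices of the prism gives a chain homotopy from $\omega$ to $S_*\omega$.
\end{proof}

\begin{lem}
\label{subdivision}
For all $j,n\geq 1$ there are $n^j$ affine mappings $\lambda:\Delta^j\to\Delta^j$, with signs $\epsilon_\lambda$, such that $\|\lambda^*\omega\|\leq\|\omega\|/n$ for every connection $\omega$. For each $j$-cycle $z$ of $K(P)$, the chain $\sum_\lambda\epsilon_\lambda\lambda^*z$ is a cycle homologous to $z$.
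\end{lem}

\begin{proof}
We use Freudenthal's subdivision \cite{freudenthal}. The hyperplanes $nt_a\in\Z$ and $n(t_a-t_b)\in\Z$ cut $\Delta^j$ into $n^j$ simplices. These are the images of mappings $\lambda(t)=(m+\pi t)/n$, with $m\in\Z^j$ and $\pi$ a permutation of the coordinates. This gives the estimate, and we let $\epsilon_\lambda$ be the sign of $\pi$.

The subdivision, together with the coordinatewise order of its vertices, restricts to the corresponding subdivision of each face. The signed sums thus form a chain mapping. As for barycentric subdivision, convexity gives a chain homotopy to the identity which consists of affine pull-backs.
\end{proof}

For a finite simplicial set $Y$, let $Z(Y,Q)$ be the set of simplicial mappings $Y\to Z_\bullet(Q)$. We give it the maximum of the distances over the non-degenerate simplices of $Y$. It is complete and contains $0$. A Lipschitz mapping $u:P\to Z(Y,Q)$ is the same thing as a simplicial mapping $Y\to K_Q(P)$. When a $j$-cycle $\eta$ of $Y$ has been fixed, we write $[u]\in H_j(K(P))$ for the class of its image. Since $j\geq1$, we have $[0]=0$.

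In the next three lemmas we assume that
\begin{equation}
\label{induction}
H_i(K(P))=0\quad\mbox{for}\quad 1\leq i<j\quad\mbox{and all }P.
\end{equation}

\begin{lem}
\label{additive}
Let $u_b:P\to Z(Y,Q_b)$, $1\leq b\leq M$, be Lipschitz mappings, where the $Q_b$ lie in pairwise disjoint open balls $U_b$. Then $[\sum_bu_b]=\sum_b[u_b]$.
\end{lem}

\begin{proof}
A smooth diffeomorphism $U_b\to\R^q$ identifies $K_{U_b}(P)$ with $K(P)$. By \eqref{induction} and the K\"unneth theorem, the projections give an isomorphism
\[H_j\Big(\prod_bK_{U_b}(P)\Big)\cong\bigoplus_bH_j(K_{U_b}(P)).\]
Its inverse is induced by the inclusions of the factors, with $0$ in the other places. Now apply the simplicial mapping $\prod_bK_{U_b}(P)\to K(P)$ given by addition to the image of $\eta$ under $(u_1,\ldots,u_M)$.
\end{proof}

Let $\B$ be the closed unit ball of $\R^q$. The following lemma closes up every $j$-simplex to a cycle of one fixed shape.

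\begin{lem}
\label{closing}
There are a finite simplicial set $Y$, a $j$-cycle $\eta$ of $Y$ and two Lipschitz mappings $\kappa_{\pm}:Z_j(\B)\to Z(Y,\B)$ with the following property. For every $P$ and every $j$-cycle $z=\sum_b\epsilon_b\sigma_b$ of $K_\B(P)$, where $\epsilon_b=\pm1$,
\[[z]=\sum_b[\kappa_{\epsilon_b}\circ\sigma_b]\quad\mbox{in}\quad H_j(K(P)).\]
\end{lem}

\begin{proof}
We use the method of acyclic models \cite{em}. The identity of $Z_i(\B)$ is an $i$-simplex $\iota_i$ of $K_\B(Z_i(\B))$, and every $i$-simplex $\sigma$ of $K_\B(P)$ equals $\sigma^\#\iota_i$. For $0\leq i<j$ we construct homomorphisms
\[h:C_i(K_\B(P))\to C_{i+1}(K(P)),\]
natural in $P$, such that $\partial h+h\partial$ is the inclusion in the degrees $1\leq i<j$.

Put $h=0$ in degree zero, and note that $\partial=0$ in degree one since there is only one vertex. Suppose that $h$ is defined in degrees below $i$, where $1\leq i\leq j$. Then $\iota_i-h\partial\iota_i$ is a cycle of $K(Z_i(\B))$. If $i<j$, it is the boundary of a chain $d_i$, by \eqref{induction} applied to the metric space $Z_i(\B)$. We set $h\sigma:=\sigma^\#d_i$. This is natural and satisfies $\partial h\sigma=\sigma-h\partial\sigma$.

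For $i=j$ we obtain a cycle $\eta_0:=\iota_j-h\partial\iota_j$. Its finitely many simplices generate a finite simplicial subset $Y_0$ of $K(Z_j(\B))$. The inclusion of $Y_0$ is a Lipschitz mapping $\kappa:Z_j(\B)\to Z(Y_0,Q)$ for some compact $Q$. For each $j$-simplex $\sigma$ of $K_\B(P)$, the image of $\eta_0$ under $\kappa\circ\sigma$ is $\sigma-h\partial\sigma$. If $z$ is a cycle, it follows that
\[[z]=[z-h\partial z]=\sum_b\epsilon_b[\kappa\circ\sigma_b].\]
By Lemma \ref{similarity}, this remains true if we follow $\kappa$ by a similarity that maps $Q$ into $\B$.

To absorb the signs, let $Y$ be the disjoint union of two copies of $Y_0$, and let $\eta$ be the difference of the two copies of $\eta_0$. The mappings $\kappa_+:=(\kappa,0)$ and $\kappa_-:=(0,\kappa)$ have the required property.
\end{proof}

We fix $Y$, $\eta$ and $\kappa_\pm$, as well as two disjoint open balls $U_0,U_1\subseteq\B$.

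\begin{lem}
\label{contraction}
If $j(r-1)<q$, there are a compact set $Q_1\subseteq U_1$ and a mapping $\Theta:Z(Y,\B)\to Z(Y,Q_1)$, with Lipschitz constant at most $1/2$, such that $[\Theta\circ u]=[u]$ for every Lipschitz mapping $u:P\to Z(Y,\B)$.
\end{lem}

\begin{proof}
Write $\eta$ as a signed sum of $L$ simplices, and let $n$ be a large integer. By Lemma \ref{subdivision}, the image of $\eta$ under any $u$ is homologous to a cycle
\[\sum_{b=1}^M\epsilon_b\,\ell_b\circ u,\qquad M=Ln^j.\]
Here $\ell_b:Z(Y,\B)\to Z_j(\B)$ is evaluation on one of the simplices of $\eta$, followed by one of the pull-backs $\lambda^*$. Its Lipschitz constant is at most $C/n$, with $C$ independent of $n$.

The ball $U_1$ contains $M$ disjoint open balls of radius $2\rho$, where $\rho=c_0M^{-1/q}$ and $c_0>0$ is independent of $n$. Let $S_b$ be the similarity of ratio $\rho$ which maps $0$ to the center of the $b$-th ball. Define
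\[\Theta(\omega):=\sum_{b=1}^MS_{b*}\,\kappa_{\epsilon_b}(\ell_b\,\omega).\]
The summands are supported in disjoint balls, so $\Theta(\omega)$ is flat. Lemmas \ref{additive}, \ref{similarity} and \ref{closing} give
\[[\Theta\circ u]=\sum_b[\kappa_{\epsilon_b}\circ\ell_b\circ u]=\Big[\sum_b\epsilon_b\,\ell_b\circ u\Big]=[u].\]

By \eqref{scaling}, the Lipschitz constant of $\Theta$ is at most
\[2\rho^{1-r}\max_\pm\mathrm{Lip}(\kappa_\pm)\,\frac Cn\;\lesssim\;n^{j(r-1)/q-1}.\]
The implied constant is independent of $n$, since $Y$, $\eta$ and $\kappa_\pm$ were chosen before $n$. The exponent is negative, so it suffices to take $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lipthm}]
The condition $j(r-1)<q$ is inherited by smaller $j$, and \eqref{induction} is empty for $j=1$. We may therefore assume \eqref{induction}.

Let $z=\sum_b\epsilon_b\sigma_b$ be a $j$-cycle of $K(P)$. By Lemma \ref{similarity} we may assume that it lies in $K_\B(P)$. Choose similarities $T_b$ that map $\B$ into pairwise disjoint open balls in $U_0$, and put
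\[u_0:=\sum_bT_{b*}(\kappa_{\epsilon_b}\circ\sigma_b).\]
This is a Lipschitz mapping $P\to Z(Y,Q_0)$ with $Q_0\subseteq U_0$ compact. By Lemmas \ref{additive}, \ref{similarity} and \ref{closing}, $[u_0]=[z]$.

For each $p\in P$, the mapping $\omega\mapsto u_0(p)+\Theta(\omega)$ sends the complete metric space $Z(Y,\B)$ to itself, since $U_0$ and $U_1$ are disjoint. It is a contraction. Let $u(p)$ be its fixed point. From
\[u(p)=u_0(p)+\Theta(u(p))\]
we see that $u$ is Lipschitz, with constant at most twice that of $u_0$. Thus the class $[u]$ is defined, and Lemmas \ref{additive} and \ref{contraction} give
\[[u]=[u_0]+[\Theta\circ u]=[z]+[u].\]
Hence $[z]=0$.
\end{proof}

\section{The connectivity and Bott's obstruction below class $C^2$}

We can now put the two halves together. Taking $P$ to be a point in Theorem \ref{lipthm} and applying Lemma \ref{straight}, we obtain the main result.

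\begin{thm}
\label{mainthm}
If $j\geq1$ and $j(r-1)<q$, then $H_j(\BD;\Z)=0$. In particular, \eqref{conjecture} holds for $1\leq r<2$, and for $r=2$ it holds in the degrees $j\leq q-1$.
\end{thm}

The case $r=1$ is Tsuboi's theorem \cite{tsuboi}, and the case $j=1$ is the part $r<q+1$ of Mather's theorem \cite{mather}.

\begin{thm}
\label{connthm}
The space $\BG$ is $(q+j)$-connected whenever $j(r-1)<q$. For $r=1+\alpha$ with $0<\alpha\leq 1$ the following hold.
\begin{enumerate}
\item If $\alpha<1$, then $\BG$ is $2q$-connected. If $\alpha=1$, it is $(2q-1)$-connected.
\item If $q/(q+1)<\alpha<1$, then $\conn\BG=2q$. If $\alpha<q/(q+1)$, then $\conn\BG>2q$.
\item If $q\geq2$, then
\[q+\frac q\alpha-1\leq\conn\BG\leq q+\frac q\alpha+\frac{q(q+1)}2+2.\]
In particular, $\BG$ is not contractible for any $\alpha>0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorems \ref{mt} and \ref{mainthm}, the connected loop space $\Omega^q\BG$ has no homology in the degrees $1,\ldots,j$. Its fundamental group is abelian, so it is $j$-connected by the Hurewicz theorem. Since $\BG$ is $q$-connected, the first statement follows. It implies (1) and the lower bounds in (2) and (3). The upper bound in (2) is Proposition \ref{gv}.

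For the upper bound in (3), let $m$ be the multiple of $4$ with
\[q/\alpha+q+N<m\leq q/\alpha+q+N+4.\]
The sum of the tautological complex line bundle on $\mathbb{CP}^{m/2}$ and a trivial bundle of rank $q-2$ has $p_1^{m/4}\neq0$. By Theorem \ref{bottthm} it is not the normal bundle of a $\Gamma^r_q$-structure. Hence $\conn\BG\leq m-2$.
\end{proof}

The next theorem locates the exponent at which a given Pontryagin class becomes an obstruction. For classes of large degree $m$ this exponent is asymptotic to $q/m$.

\begin{thm}
\label{threshold}
Let $p\in H^m(B\mathrm{GL}_q(\R);\R)$ be non-zero, with $m>2q$, and let $0<\alpha\leq1$. The pull-back of $p$ to $B\Gamma^{1+\alpha}_q$ is
\[\mbox{non-zero if}\quad\alpha<\frac q{m-q-1},\qquad\mbox{and zero if}\quad\alpha>\frac q{\max(m/2,\,m-q-N)}.\]
In particular, for odd $q\geq3$, Bott's vanishing of all real Pontryagin classes of degree above $2q$ holds for $\alpha>q/(q+1)$ and fails for $\alpha<q/(q+1)$.
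\end{thm}

\begin{proof}
In the first case the fibre is $(m-1)$-connected by Theorem \ref{connthm}, so the pull-back is injective in degree $m$. The second case is Theorem \ref{bottthm}. For odd $q\geq3$, the lowest degree above $2q$ that carries a Pontryagin class is $m=2q+2$, and there both bounds equal $q/(q+1)$.
\end{proof}

To translate these results into statements on plane fields we use Thurston's existence theorem \cite{thurstonex}. It says that a plane field of codimension $q\geq2$ is homotopic to the tangent field of a $C^2$ foliation if its normal bundle is that of a $\Gamma^2_q$-structure.

\begin{thm}
\label{planefields}
Let $q\geq2$. On a smooth manifold of dimension at most $2q$, every plane field of codimension $q$ is homotopic to the tangent field of a $C^2$ foliation. On the other hand, for odd $n$ the holomorphic contact distribution of $\mathbb{CP}^n$ is not homotopic to the tangent field of any $C^{1+\alpha}$ foliation with $2/(n-1)<\alpha\leq 1$.
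\end{thm}

\begin{proof}
The first statement follows from Theorem \ref{connthm}(1) and Thurston's theorem. The contact distribution, which is Bott's original example, has real codimension two and normal bundle $\mathcal{O}(2)$. Thus $p_1^{(n-1)/2}\neq0$, and Theorem \ref{bottthm} applies with $q=2$ and $k=n-1$.
\end{proof}

We finish with a remark on what is not proved here. At $r=2$ and $j=q$, our bound for the Lipschitz constant in Lemma \ref{contraction} no longer tends to zero. For $q=1$ this is Mather's exceptional case $r=q+1$. For $r>2$ we reach only the degrees $j<q/(r-1)$, so the Haefliger--Thurston conjecture in class $C^\infty$ is untouched. Below $C^2$, Theorem \ref{connthm} gives the exact connectivity only for $\alpha>q/(q+1)$. For smaller $\alpha$ and $q\geq2$ it leaves an interval whose length is independent of $\alpha$, coming mostly from the forms $\theta_{ab}$. In codimension one there are no Pontryagin classes, and we have no upper bound for $\alpha\leq1/2$.

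\end{document}
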